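# HYPERSCALING OF THE 3-D ISING MODEL ON PERIODIC LATTICES

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We prove that the renormalized coupling $g_R(K,L)$ of the nearest-neighbor 3D Ising model on $L^3$ periodic lattices lies between two positive constants. The bounds are uniform in $L$ and in $K$, from the high-temperature phase through the finite size scaling window on both sides of $K_c$. Hyperscaling therefore holds in either order of the limits $L\to\infty$ and $K\uparrow K_c$, and along every path between them. No critical exponent is assumed to exist. The proof starts from recent estimates for the infinite critical lattice and transfers them to other couplings through a monotone crossing probability. We also obtain an infrared bound that is uniform along the majority-rule flow.

## 1. Introduction

In 1996 Gupta and Tamayo [1] used Monte Carlo Renormalization Group (MCRG) and finite size scaling data on lattices up to $256^3$ to estimate the critical coupling and exponents of the 3D Ising model. These estimates have since been sharpened to $K_c=0.221654626(5)$ [2], and $\eta=0.03629761(5)$, $\nu=0.6299710(1)$ [3]. Their remaining claim concerned hyperscaling. They found $g_R=5.23(10)$ at a crossing point, but the value drifted downward with $L$, so the data gave no lower bound. This paper supplies that bound as a theorem. It contains no simulations and does not improve the numerical values.

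The rigorous history is as follows. Glimm and Jaffe [4] bounded the infinite volume coupling from above, and the model is known to be trivial for $d\ge4$ [5,6]. For $d=3$, Duminil-Copin and Panis [7] showed that $\eta\le1/2$ if $\eta$ exists. In 2026 Huang [8] proved a bubble bound at $K_c$ (see also [9]). Li, Mei and Xia [10] used it to show that the magnetization induced by a plus boundary is comparable to the square root of the two-point function. These results concern the infinite lattice at $K_c$. They leave the periodic lattice and the dependence on $K$ to be treated. The latter matters because the limits $L\to\infty$ and $K\to K_c$ are not expected to commute [11].

We use the definitions of [1]. On the periodic lattice of volume $V=L^3$ let $M=\sum_x\sigma_x$ and $G(x)=\langle\sigma_0\sigma_x\rangle$. Let $\hat G$ be the Fourier transform of $G$, $\chi=\hat G(0)$, and $k_0=(2\pi/L,0,0)$. Then

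$$
U=3-\frac{\langle M^4\rangle}{\langle M^2\rangle^2},\qquad
\xi^2=\frac1{k_0^2}\Big(\frac{\chi}{\hat G(k_0)}-1\Big),\qquad
g_R=\Big(\frac L\xi\Big)^3U. \tag{1.1}
$$

Write $G_c(x)$ for the two-point function on $\mathbb Z^3$ at $K_c$, and $G_c(r)=G_c(re_1)$. The notation $a\asymp b$ means that $a/b$ lies between two positive constants.

**Theorem.** *Fix $0<K_0<K_c$ and $W\ge1$. There are constants $c,C>0$ and $L_0$ such that*

$$
c\le g_R(K,L)\le C \tag{1.2}
$$

*for all $L\ge L_0$ and all $K\ge K_0$ with $\chi(K,L)\le W\chi(K_c,L)$. This range contains the whole interval $[K_0,K_c]$. On the part of the range with $K\ge K_c$,*

$$
U\asymp1,\qquad \xi\asymp L,\qquad \chi\asymp L^3G_c(L). \tag{1.3}
$$

The bound on $U$ at $K_c$ alone is a short step from [10]. The main new content is the uniformity in $K$, together with the control of $\xi$. The estimates of [8,10] are comparisons between quantities that all change with $K$, so they do not pass directly to other couplings. We extract from them a bound on a crossing probability, which is monotone in $K$. The idea that bounded crossing probabilities imply hyperscaling comes from the work of Borgs, Chayes, Kesten and Spencer on percolation [12].

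Section 2 lists the results we quote, and Section 3 bounds the crossing probability. Sections 4–6 express $\xi$ and $U$ in terms of a single length $\ell$. Section 7 completes the proof and discusses the MCRG flow.

## 2. Correlation inequalities and the critical two-point function $G_c$

Let $|x|$ be the maximum norm, or the corresponding periodic distance, and let $B_R=\{|x|\le R\}$. At coupling $K$ we define:

- $G_R(y)=\langle\sigma_0\sigma_y\rangle$ in $B_R$ with free boundary, set to zero for $y\notin B_R$;
- $\chi_R=\sum_yG_R(y)$;
- $m_R=\langle\sigma_0\rangle$ in $B_R$ with all outside spins fixed to $+$.

Thus $\chi_R\ge1$ increases with $R$, and $m_R$ decreases. A superscript $c$ means $K=K_c$, and $\langle\cdot\rangle_c$ is the critical state on $\mathbb Z^3$. The constants $c,C$ may change from line to line. They depend only on $K_0$ until $W$ appears in Section 7.

We use Griffiths' inequalities and the Fortuin–Kasteleyn (FK) representation [13] freely. We also use the following facts, valid for any finite Ising ferromagnet.

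1. In non-negative fields, $\langle\sigma_x;\sigma_y\rangle$ is non-increasing in each field (GHS [14]).
2. In arbitrary real fields, $\langle\sigma_x;\sigma_y\rangle$ is at most its zero field value (Ding, Song and Sun [15, Cor. 1.3]).
3. In zero field the fourth Ursell function satisfies $0\le-u_4(x_1,x_2,x_3,x_4)\le2\langle\sigma_{x_1}\sigma_{x_2}\rangle\langle\sigma_{x_3}\sigma_{x_4}\rangle$ [16,5]. Moreover $-u_4$ is non-decreasing in each coupling [17].
4. In zero field, $\langle e^{hM}\rangle=e^{bh^2}\prod_j(1+h^2/\alpha_j^2)$ with $b\ge0$ and real $\alpha_j$ (Lee–Yang, in the form of [18]).

At $K_c$ we need three recent estimates, each uniform in $R\ge1$:

$$
\sum_{x\in B_R}G_c(x)^2\le CR^3G_c(R)^2, \tag{2.1}
$$

$$
m_R^c\asymp G_c(R)^{1/2}, \tag{2.2}
$$

$$
\langle 1_E\rangle^+_{B_{4R}}\le C\langle 1_E\rangle_c\quad\text{for every event $E$ depending on the spins in }B_R. \tag{2.3}
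$$

Eq. (2.1) is the bubble bound of [8,9], quoted as (UB) in [10]. Given (2.1), Eq. (2.2) is Proposition 1.3 of [10], and Eq. (2.3) is their Proposition 3.1 with patch radius $R$. We know [8,9] only through the account in [10].

By the Messager–Miracle-Solé inequalities [19], $G_c(r)$ is non-increasing and $G_c(|x|_1)\le G_c(x)\le G_c(|x|)$. Together with (2.1) and the Cauchy–Schwarz inequality, this gives

$$
\sum_{x\in B_R}G_c(x)\asymp R^3G_c(R). \tag{2.4}
$$

The sliding-scale infrared bound [6, Thm. 5.6] states that $R^{-2}\sum_{B_R}G_c\le Cr^{-2}\sum_{B_r}G_c$ for $r\le R$. Also, the left side of (2.1) is at least $cr^3G_c(r)^2$. Hence

$$
c\,(r/R)^{3/2}\le \frac{G_c(R)}{G_c(r)}\le C\,r/R\qquad(1\le r\le R). \tag{2.5}
$$

## 3. Crossing probability $\theta$

We first need a version of Simon's inequality that loses only a constant factor. The proof cancels the spin means on a separating set by a field and then varies the couplings. This device is due to [9] and [10, Lemma 4.1], and capacity estimates of a similar kind are used in [8]. We give a one-sided linear version with a full proof.

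**Lemma 1.** *Consider a finite ferromagnet in zero field. Let $A,X_1,X_2$ be disjoint sets of sites such that every path from $X_1$ to $X_2$ meets $A$. Let $F_i$ be a linear combination of the spins in $X_i$ with non-negative coefficients. For $f\ge0$ on $A$ write $\sigma(f)=\sum_af_a\sigma_a$, and put*

$$
p(F)=\max_{f\ge0,\ f\ne0}\frac{\langle F\sigma(f)\rangle}{\langle\sigma(f)^2\rangle^{1/2}}.
$$

*Then $\langle F_1F_2\rangle\le2p(F_1)\,p(F_2)$.*

*Proof.* Let $H$ be any real linear combination of spins. Apply fact 2 to the perturbation $tH$ and expand to second order in $t$. This gives

$$
\langle\sigma_x\sigma_y;H^2\rangle\le2\langle\sigma_xH\rangle\langle\sigma_yH\rangle. \tag{3.1}
$$

Let $J$ denote the couplings and put $F=F_1+F_2$. For $0\le J'\le J$ define

$$
\Phi(J')=\min_{f\ge0}\big\langle(F-\sigma(f))^2\big\rangle_{J'}.
$$

The covariance matrix of the spins is positive definite, so the minimizer $f$ is unique and continuous in $J'$. Hence $\Phi$ is differentiable, and its derivatives can be computed at fixed $f$.

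Set $H=F-\sigma(f)$ and $u(x)=\langle\sigma_xH\rangle_{J'}$. The conditions for a minimum are

$$
u(a)\le0,\qquad f_au(a)=0\qquad(a\in A).
$$

By (3.1), $\partial\Phi/\partial J'_{xy}\le2u(x)u(y)$.

Fix $\epsilon>0$ and let $J^*$ maximize $\Phi(J')-\epsilon\sum_eJ'_e$. If $J^*_{xy}>0$, then $\partial\Phi/\partial J'_{xy}\ge\epsilon$ at $J^*$, and so $u(x)u(y)>0$.

Suppose some $a\in A$ lies on a bond with $J^*>0$. Then $u<0$ on the whole component of $a$ in the graph $\{J^*>0\}$. It follows that $f$ vanishes on that component. Different components are uncorrelated, so $u(a)=\langle\sigma_aF\rangle_{J^*}\ge0$, a contradiction.

Thus every site of $A$ is isolated for $J^*$, and $\langle F_1F_2\rangle_{J^*}=0$. Taking $f=0$ and using Griffiths' inequality,

$$
\Phi(J^*)\le\langle F_1^2\rangle_J+\langle F_2^2\rangle_J.
$$

Letting $\epsilon\to0$ gives the same bound for $\Phi(J)=\langle F^2\rangle_J-p(F)^2$. Therefore

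$$
2\langle F_1F_2\rangle\le p(F)^2\le\big(p(F_1)+p(F_2)\big)^2.
$$

Replace $F_1,F_2$ by $tF_1,F_2/t$ and minimize over $t>0$. ∎

For $1\le r<R$, contract $B_r$ to a single site $w$ and the exterior of $B_R$ to a single site $o$. Define

$$
\theta_K(r,R)=\langle\sigma_w\sigma_o\rangle.
$$

This is the FK probability of crossing the annulus when its two boundaries are wired separately. It is non-decreasing in $K$. By comparison of boundary conditions, it bounds the probability of crossing the annulus both in $B_R$ with plus boundary and on a periodic lattice with $L\ge2R+4$.

**Proposition 2.** *For all $K\le K_c$,*

$$
\theta_K(r,R)\le C\Big(\frac{G_c(R)}{G_c(r)}\Big)^{1/2}\le C\Big(\frac rR\Big)^{1/2}.
$$

*Proof.* It suffices to take $K=K_c$. Let $E$ be the event that all spins in $B_r$ are $+$, and put $\nu=\langle\,\cdot\,|E\rangle_c$. Given the spins outside $B_{4r}$, the probability of $E$ is largest when they are all $+$. By (2.3), the restriction of $\nu$ to those spins has density at most $C$ with respect to $\langle\cdot\rangle_c$.

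Consider the layers $A_j=\{|x|=S_j\}$ with $S_j=2^{j+2}r$ and $j=1,\dots,N$. For $f\ge0$ on $A_j$,

$$
\langle\sigma(f)^2\rangle_c\ge G_c(6S_j)\Big(\sum_a f_a\Big)^2\ge c\,G_c(S_j)\Big(\sum_a f_a\Big)^2. \tag{3.2}
$$

Among such $f$ with $\langle\sigma(f)^2\rangle_c=1$, choose one maximizing $\nu(\sigma(f))$. Call the resulting function $Y_j$, and put $q_j=\nu(Y_j)$.

For $i<j$ the layers are at distance at least $S_j/2$. Eqs. (3.2) and (2.5) then give

$$
\langle Y_iY_j\rangle_c\le C\Big(\frac{G_c(S_j)}{G_c(S_i)}\Big)^{1/2}\le C\,2^{-(j-i)/2}.
$$

Consequently

$$
\sum_jq_j\le C\Big\langle\Big(\sum_jY_j\Big)^2\Big\rangle_c^{1/2}\le C\sqrt N.
$$

Fix $N$, independently of $r$, so large that some $q_j\le1/4$. We use this layer as the separator $A$, and take $R\ge2S_N$.

For $x\in A$ the contracted model satisfies

$$
\langle\sigma_w\sigma_x\rangle\le\nu(\sigma_x)+m^c_{\lceil R/2\rceil},\qquad
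\langle\sigma_o\sigma_x\rangle\le m^c_{\lceil R/2\rceil}+\theta\,\langle\sigma_w\sigma_x\rangle. \tag{3.3}
$$

For the first inequality, fix both $w$ and $o$ to $+$. By fact 1 the magnetization is subadditive in non-negative fields, so it is at most the sum of the magnetizations produced by $w$ and $o$ separately. For the second, fix $\sigma_w=+$ and write $\langle\sigma_o\sigma_x\rangle$ as a covariance plus the product of means $\theta\langle\sigma_w\sigma_x\rangle$. By fact 1 the covariance is at most the correlation with $w$ deleted, which is at most $\langle\sigma_x\rangle^+_{B_R}$.

Contraction increases correlations, so $\langle\sigma(f)^2\rangle\ge\langle\sigma(f)^2\rangle_c$. Eqs. (2.2), (2.5), (3.2) and (3.3) now give

$$
p(\sigma_w)\le\tfrac14+\varepsilon,\qquad p(\sigma_o)\le\varepsilon+\theta\,p(\sigma_w),\qquad
\varepsilon=C\Big(\frac{G_c(R)}{G_c(r)}\Big)^{1/2}.
$$

If $R/r$ exceeds a large constant, then $\varepsilon\le1/4$. Lemma 1 gives $\theta\le p(\sigma_o)\le\varepsilon+\theta/2$, and so $\theta\le2\varepsilon$. For bounded $R/r$ the claim follows from $\theta\le1$ and (2.5). ∎

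We fix an integer $\lambda\ge2$ such that

$$
\theta_K(r,\lambda r)\le\tfrac12\qquad\text{for all }r\ge1,\ K\le K_c. \tag{3.4}
$$

## 4. Susceptibility $\chi$

Throughout Sections 4–6 we take $K_0\le K\le K_c$ and $L\ge8\lambda$. The only three-dimensional critical input used in these sections is (3.4).

**Lemma 3.** *For all $R\ge1$, $\ m_R^2\le C\chi_R/R^3$.*

*Proof.* Work in $B_{\lambda r}$ with plus boundary. Let $Z$ be the number of sites of $B_r$ joined to the boundary by FK bonds. By (3.4), $Z=0$ with probability at least $1/2$, so

$$
(\mathbb EZ)^2\le2\operatorname{Var}Z.
$$

The variable $Z$ is the conditional mean of $\sum_{B_r}\sigma_x$ given the bonds. Its variance is therefore at most that of $\sum_{B_r}\sigma_x$, which by fact 1 is at most $|B_r|\chi_{(\lambda+1)r}$. On the other hand $\mathbb EZ\ge|B_r|\,m_{(\lambda+1)r}$. Hence

$$
m_{(\lambda+1)r}^2\le2\chi_{(\lambda+1)r}/|B_r|.
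$$

Take $r=\lfloor R/(\lambda+1)\rfloor$ and use monotonicity in the radius. The case $R\le\lambda$ is trivial. ∎

**Lemma 4.** *For $1\le R\le L/2-2$ and every site $y$ of the periodic lattice,*

$$
G(y)\le G_R(y)+C\chi_R/R^3. \tag{4.1}
$$

*Proof.* The case $R<8$ is trivial. Otherwise put $\rho=\lfloor R/4\rfloor-1\ge R/12$.

If $|y|>R/2$, the boxes $B_\rho$ and $y+B_\rho$ are not adjacent. Fixing all other spins to $+$ gives $G(y)\le m_\rho^2$.

If $|y|\le R/2$, fix the spins outside $B_R$ to $+$. Fact 1 gives $G(y)\le G_R(y)+m_\rho^2$.

In both cases Lemma 3 finishes the proof. ∎

Put $R_0=\lfloor L/(8\lambda)\rfloor$.

**Lemma 5.** *If $1\le r\le R_0$ and $|k|_1\le1/(\lambda r)$, then $\hat G(k)\ge\chi_r/8$.*

*Proof.* Let $D$ be the union of the FK clusters that meet the exterior of $B_{\lambda r}$. By (3.4), $D$ misses $B_r$ with probability at least $1/2$. Given $D$, the remaining bonds have the free FK law on the complement of $D$. The cluster $\mathcal C_0$ of the origin therefore satisfies

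$$
\mathbb E\big[|\mathcal C_0|;\ \mathcal C_0\subset B_{\lambda r}\big]\ge\chi_r/2.
$$

Now $V\hat G(k)=\mathbb E\sum_{\mathcal C}\big|\sum_{y\in\mathcal C}e^{ik\cdot y}\big|^2$. A cluster contained in a translate of $B_{\lambda r}$ contributes at least $(|\mathcal C|\cos1)^2\ge|\mathcal C|^2/4$. Translation invariance gives the result. ∎

Summing (4.1) over $y$ with $R=R_0$ gives, for a constant $C_1\ge4$,

$$
\chi_{R_0}\le\chi\le C_1\chi_{R_0}. \tag{4.2}
$$

We can therefore define

$$
\ell=\ell(K,L)=\min\{r\ge1:\ \chi_r\ge\chi/C_1\}\le R_0. \tag{4.3}
$$

This is the radius of the smallest free box that carries a fixed fraction of the periodic susceptibility. By Lemma 5,

$$
\hat G(k)\ge c\chi\qquad\text{for }|k|_1\le1/(\lambda\ell). \tag{4.4}
$$

This range includes $k_0$.

## 5. Correlation length $\xi$

We show that correlations decay exponentially beyond $\ell$, and that they do not decay much earlier.

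**Lemma 6.** *For $j=2,3$, $\ \sum_y|y|^jG(y)\le C\ell^j\chi$.*

*Proof.* Let $R=N\ell$, where $N$ is a large integer chosen below. If $R>L/2-2$, every site has $|y|\le C\ell$ and there is nothing to prove. Otherwise take the separator $A=\{|x|=R+1\}$.

We need a lower bound on $\langle\sigma(f)^2\rangle$ for $f\ge0$ on $A$. Put $j_0=\lfloor L/(6\pi\lambda\ell)\rfloor$ and introduce the Fejér kernel

$$
\Psi(x)=\prod_{i=1}^3\frac1{L(j_0+1)}\Big(\frac{\sin(\pi(j_0+1)x_i/L)}{\sin(\pi x_i/L)}\Big)^2\ge0.
$$

Its Fourier transform takes values in $[0,1]$ and is supported in $|k|_1\le1/(\lambda\ell)$. Since $2\ell\le L/(j_0+1)\le6\pi\lambda\ell$, we also have $\Psi(x)\ge c\ell^{-3}$ for $|x|\le\ell$.

Eq. (4.4) and the positivity of $\hat G$ give $\hat G\ge c\chi\hat\Psi$ at every momentum. Divide $A$ into at most $C(R/\ell)^2$ patches of diameter at most $\ell$. Keeping only pairs within a patch and applying Cauchy–Schwarz,

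$$
\langle\sigma(f)^2\rangle\ge c\chi\sum_{x,y}f_xf_y\Psi(x-y)\ge\frac{c\chi}{\ell R^2}\Big(\sum_af_a\Big)^2. \tag{5.1}
$$

Let $T(n)=\sum_{|y|>n}G(y)$. For $n\ge R+1$ apply Lemma 1 with $F_1=\sigma_0$ and $F_2=\sum_{|y|>n}\sigma_y$. For $a\in A$, Eq. (4.1) gives $\langle F_1\sigma_a\rangle\le C\chi/R^3$, while $\langle F_2\sigma_a\rangle\le T(n-R-1)$. With (5.1),

$$
T(n)\le C\,\frac{\ell R^2}{\chi}\cdot\frac{\chi}{R^3}\,T(n-R-1)=\frac CN\,T(n-R-1).
$$

Here $C$ does not depend on $N$, so we can choose $N$ with $C/N\le1/2$. Then $T(i(R+1))\le2^{-i}\chi$ for every $i\ge0$, and the lemma follows by summation. ∎

For the reverse bound suppose first that $\ell$ is large. Sum (4.1) with $R=\ell-1$ over $|y|\le\epsilon\ell$. For a small fixed $\epsilon$ and all $\ell\ge\ell_0$,

$$
\sum_{|y|\le\epsilon\ell}G(y)\le\chi_R\Big(1+C\frac{(2\epsilon\ell+1)^3}{R^3}\Big)\le2\chi_R<\frac\chi2.
$$

If instead $\ell<\ell_0$, then $\chi\le C_1\chi_\ell\le C$, while $G(e_1)\ge\tanh K_0$. In both cases

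$$
\sum_y|y|^2G(y)\ge c\,\ell^2\chi.
$$

We have $1-\cos t\asymp t^2$ for $|t|\le\pi$. Using cubic symmetry and Lemma 6,

$$
\chi-\hat G(k_0)\asymp k_0^2\sum_y|y|^2G(y)\asymp k_0^2\ell^2\chi.
$$

Also $\hat G(k_0)\asymp\chi$ by (4.4). The definition (1.1) now gives

$$
\xi\asymp\ell. \tag{5.2}
$$

## 6. Binder's cumulant $U$

**Upper bound.** The fourth cumulant of $M$ equals $-UV^2\chi^2$, and it is the sum of $u_4$ over all quadruples of sites. In each quadruple choose a pair at maximal distance, in one of six ways, and apply fact 3 to that pairing. If the pair has separation $y$, the third point has at most $(2|y|+1)^3$ positions, and the sum over the fourth gives $\chi$. By Lemma 6,

$$
UV^2\chi^2\le12V\chi\sum_y(2|y|+1)^3G(y)\le CV\chi^2\ell^3. \tag{6.1}
$$

**Lower bound.** A small value of $U$ forces a nearly linear response to a uniform field $h>0$. By fact 4, the second and fourth cumulants of $M$ are $2b+2\sum\alpha_j^{-2}$ and $-12\sum\alpha_j^{-4}$. Since $1/(\alpha^2+h^2)\ge\alpha^{-2}-h^2\alpha^{-4}$,

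$$
\langle\sigma_0\rangle_h\ge h\chi-\tfrac16h^3UV\chi^2.
$$

Consequently

$$
\langle\sigma_0\rangle_h\le\tfrac12h\chi\quad\Longrightarrow\quad UV\ge\frac{3}{\chi h^2}. \tag{6.2}
$$

Suppose $\ell\ge2$ and put $R=\ell-1$, so that $\chi_R<\chi/4$. Fix the spins outside $B_R$ to $+$ and integrate fact 1 in the field. This gives

$$
\langle\sigma_0\rangle_h\le m_R+h\chi_R.
$$

The hypothesis of (6.2) therefore holds at $h=4m_R/\chi$. By Lemma 3,

$$
UV\ge\frac{3\chi}{16m_R^2}\ge cR^3\frac{\chi}{\chi_R}\ge c\ell^3.
$$

If $\ell=1$, take $h=2/\chi$ and use $\langle\sigma_0\rangle_h\le1$. Then (6.2) gives $UV\ge3\chi/4\ge3/4$. Together with (6.1),

$$
U\asymp(\ell/L)^3. \tag{6.3}
$$

## 7. Renormalized coupling $g_R$ and hyperscaling

**Couplings $K\le K_c$.** The length $\ell$ cancels between (5.2) and (6.3). This proves (1.2) for all $K\in[K_0,K_c]$ and $L\ge8\lambda$.

**The critical point.** Eq. (2.4) bounds $\chi_r^c$ from above, and Lemma 3 with (2.2) bounds it from below. Thus

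$$
\chi_r^c\asymp r^3G_c(r). \tag{7.1}
$$

By (4.2) and (2.5), the periodic susceptibility at $K_c$ is $\chi^c\asymp L^3G_c(L)$. The definition of $\ell$ and (2.5) give

$$
cL^3G_c(L)\le\ell^3G_c(\ell)\le C(\ell/L)^{3/2}L^3G_c(L).
$$

Hence $\ell\asymp L$, and (1.3) at $K_c$ follows from (5.2) and (6.3).

**The window above $K_c$.** Now let $K\ge K_c$ with $\chi\le W\chi^c$. We display the dependence on $W$.

By fact 3, $U\chi^2$ is non-decreasing in $K$. So

$$
cW^{-2}\le U\le2. \tag{7.2}
$$

The difference $\chi-\hat G(k_0)=\sum_y(1-\cos k_0\cdot y)G(y)$ is also non-decreasing in $K$. At $K_c$ it is at least $c\chi^c$, by Section 5 and $\ell\asymp L$. Since $\hat G(k_0)\le W\chi^c$,

$$
k_0^2\xi^2\ge c/W. \tag{7.3}
$$

To bound $\xi$ from above we use the fact that $\hat G(k)\le\hat G(k_0)$ for all $k\ne0$. To see this, fix the transverse momentum. The transfer matrix is positive definite, so the correlation between planes at distance $n$ is a non-negative combination of the functions $e^{-\omega n}+e^{-\omega(L-n)}$ with $\omega\ge0$. For $\omega>0$ such a function has Fourier transform

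$$
\frac{(1-e^{-\omega L})\sinh\omega}{\cosh\omega-\cos k_1},
$$

and for $\omega=0$ it contributes only at $k_1=0$. Thus $\hat G$ is non-increasing in each $|k_i|\le\pi$, which proves the claim.

For $2\le r\le L/8$, Griffiths' inequality, (7.1) and Parseval's identity give

$$
c\,r^6G_c(r)\le\Big\langle\Big(\sum_{x\in B_r}\sigma_x\Big)^2\Big\rangle\le\frac{\chi|B_r|^2}V+\hat G(k_0)|B_r|.
$$

Hence

$$
\hat G(k_0)\ge r^3\big(c\,G_c(r)-CW\,G_c(L)\big).
$$

Take $r=\lfloor\epsilon L/W\rfloor$ with a small fixed $\epsilon$, and $L$ large enough that $r\ge2$. By (2.5), $G_c(r)\ge c(W/\epsilon)G_c(L)$, so the first term dominates. This gives $\hat G(k_0)\ge cW^{-2}\chi^c$, and therefore

$$
k_0^2\xi^2\le CW^3. \tag{7.4}
$$

Eqs. (7.2)–(7.4), with $\chi^c\le\chi\le W\chi^c$, give (1.2) and (1.3). This completes the proof of the Theorem. ∎

**Exponents.** At $K_c$, the power $w^*$ in the ansatz $g_R\sim L^{-w^*}$ of [1] is exactly zero, with no logarithmic factor. Because the constants in (1.2) are uniform, we may also let $L\to\infty$ at fixed $K<K_c$. The fourth cumulant per site then has magnitude comparable to $\chi^2\xi^3$ up to $K_c$. If the exponents of $\chi$, of $\xi$ and of this cumulant exist, this is the hyperscaling relation $2\Delta=\gamma+3\nu$ for the gap exponent $\Delta$.

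**The MCRG flow.** Let $s^{(n)}_x$ be the block spins at $K_c$ after $n$ majority-rule steps with scale factor 2, ties being broken by independent fair coins. On $\mathbb Z^3$, and on periodic lattices with $L$ divisible by $2^n$,

$$
\langle s^{(n)}_0s^{(n)}_x\rangle\le C\,\frac{G_c(2^n|x|)}{G_c(2^n)}\le\frac C{|x|}\qquad(x\ne0), \tag{7.5}
$$

with $C$ independent of $n$.

To prove this, put $r=2^n$ and assume $|x|\ge6$, the other cases being trivial. After averaging over the coins, a block spin is an odd increasing function, bounded by 1, of the spins in a translate of $B_r$. Surround the two blocks by boxes of radius $R=r|x|/2-1$, rounded down, and condition on all spins outside them. The two block spins are then independent.

Each conditional mean is bounded in absolute value by its value under plus boundary. That value is at most $\theta_{K_c}(r,R)$, because an odd function has conditional mean zero when no FK path joins $B_r$ to the boundary. Proposition 2 and (2.5) now give (7.5). In particular, the critical flow cannot approach the low-temperature fixed point.

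## 8. Conclusions

The renormalized coupling of the 3D Ising model is bounded away from zero and infinity on all large periodic cubes, throughout the approach to $K_c$ from high temperature and across the scaling window. This gives the lower bound that the data of [1] could not provide. It covers the critical finite size limit, the thermodynamic limit, and the crossover between them in one statement.

The proof does not give numerical values for the constants. It also does not show that $g_R(K_c,L)$ converges, or that the two orders of limits give different values, as the numerical results indicate. Along the majority-rule flow we have only the upper bound (7.5), and a matching lower bound remains to be proved.
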